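\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\pr{\mathrm{Pr}}
\def\ex{\mathrm{E}}
\def\tr{\operatorname{tr}}
\def\C{\mathcal C}
\def\R{\mathcal R}

\begin{document}

\title[Two elements in one cycle]{On the cycles of a product of two permutations and the communication complexity of $s$--$t$ connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two players, each holding a permutation of $[n]$, must decide whether two given elements lie in one cycle of the product. We prove that every bounded-error randomized protocol needs $\Omega(n\log n)$ bits. This determines the randomized communication complexity of $s$--$t$ connectivity, and it gives a superlinear randomized lower bound for bipartite perfect matching. The proof estimates $\det(I-zM)$, where $M$ is the product of the mean matrices of the two factors.
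\end{abstract}

\maketitle

\section{Introduction}
Two given elements of $[n]=\{1,\dots,n\}$ lie in the same cycle of a uniformly random permutation with probability $1/2$. For a product of independent random permutations the question is harder. It has been answered in detail when the factors are random maximal cycles; see Stanley \cite{Stanley}, Bernardi et al.\ \cite{Bernardi}, and B\'ona and Pittel \cite{BP}.

In this paper the two factors are uniform on {\em arbitrary} sets of permutations. Such pairs of sets are the basic objects of communication complexity. Suppose that Alice holds one factor, Bob holds the other, and they want to know whether $s$ and $t$ lie in the same cycle of the product. They may share random coins, talk for any number of rounds, and err with probability $1/3$. Following the cycle of $s$ costs $O(n\log n)$ bits. We show that this is optimal up to a constant factor.

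\subsection{Motivation and recent results}
Our question is a special case of {\em $s$--$t$ connectivity}, where the edges of an $N$-vertex graph are divided between the players, who must decide whether two given vertices are joined by a path. The study of such problems goes back to Babai, Frankl and Simon \cite{BFS}. In 1988 Hajnal, Maass and Tur\'an \cite{HMT} proved that the deterministic complexity of $s$--$t$ connectivity is $\Theta(N\log N)$. For randomized protocols, the best lower bound we know of is $\Omega(N)$, which comes from set disjointness.

The situation is the same for {\em bipartite perfect matching}. Blikstad et al.\ \cite{BBEMN} found a protocol with $O(N\log^2N)$ bits and gave a deterministic lower bound of $\Omega(N\log N)$. They left open the problem of proving any superlinear randomized lower bound.

More is known about connectivity of the whole graph. Raz and Spieker \cite{RS} proved that certifying that a product of two permutations is a maximal cycle takes $\Omega(N\log\log N)$ bits. Very recently Zhang \cite{Zhang} determined the nondeterministic complexity of connectivity to be $\Theta(N\log N)$. The same paper gives randomized lower bounds of $\Omega(N\log\min\{1/\varepsilon,N\})$ for error $\varepsilon$, and of $\Omega(r^{-1}N\log N)$ for constant error and $r$ rounds. One and two rounds had been treated in \cite{SW} and \cite{RRV}.

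The bounds of \cite{RS} and \cite{Zhang} that allow unlimited interaction are proved by showing that every rectangle of inputs on which the answer is almost always ``yes'' is small. No such argument can give a superlinear bound for our two problems, because both answers have certificates of $O(N)$ bits. That $s$ and $t$ are disconnected is certified by a cut. That they are connected is certified by the degrees of a connecting path in Alice's graph and in Bob's graph, since a graph whose only odd vertices are $s$ and $t$ connects them. For matchings, one names either a set violating Hall's condition or the vertices matched by Alice's edges. So the inputs can be {\em covered} by $2^{O(N)}$ rectangles with constant answer, and a proof must use the fact that a protocol {\em partitions} them.

\subsection{Overview: methods and results}
Our main result is Theorem \ref{main}. It states that every partition of the pairs of permutations into at most $n^{cn}$ rectangles, with one answer on each, is wrong on a constant fraction of the pairs. Here $c>0$ is an absolute constant.

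One step of the proof resembles the method of B\'ona and Pittel \cite{BP}, who build on Pittel \cite{Pittel}. They use two facts. The Fourier transform of a product of independent factors is the product of their transforms, and the hook characters of a permutation $\sigma$ are read off from the single polynomial $\det(I-z\sigma)$. For conjugacy classes the transforms are scalars, and exact formulas follow. For arbitrary sets they are matrices, and we have only inequalities. We evaluate the same polynomial at the product $M$ of the two transforms in the permutation representation. The size of $\det(I-zM)$ near $z=1$ turns out to control both the number of short cycles of $\sigma$ and the mixing of the Markov chain $M$. The definitions are in Section \ref{prelim}.

In Section \ref{decomp} we refine a given partition into regular pieces, by minimizing a cost. Fixing the coordinates that are too predictable is an idea from the simulation theorems of Raz and McKenzie \cite{RM} and G\"o\"os, Pitassi and Watson \cite{GPW}. Using entropy to split a measure into nearly independent pieces is also a known device; see Austin \cite{Austin}. In Section \ref{walks} we show that on a regular piece, $\sigma$ follows short walks at least about as often as the chain $M$ does.

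Section \ref{hooks} is where disjointness of the pieces is used. If $M$ mixes slowly, then $\det(I-zM)$ behaves as if it had a double zero at $z=1$, and $\sigma$ has nearly twice as many short cycles as a uniformly random permutation. The pieces must average out to the uniform distribution, so many of them mix quickly. In Section \ref{error} we see that on such a piece the orbit of $s$ has a fair chance of reaching either $s$ or $t$ soon, so that neither answer is safe.

Finally, in Section \ref{conseq}, we deduce that $s$--$t$ connectivity has randomized complexity $\Theta(N\log N)$, and that bipartite perfect matching needs $\Omega(N\log N)$ bits. We also obtain randomized lower bounds for matroid intersection and pointer chasing. For matching in general bipartite graphs, a factor of $\log N$ remains between our bound and the protocol of \cite{BBEMN}.

\section{Preliminaries}\label{prelim}
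Let $X$ and $Y$ be disjoint sets of size $n$, and fix distinct $s,t\in X$. An {\em input} is a pair of bijections $a:X\to Y$ and $b:Y\to X$. Put $\sigma=b\circ a$, and let $\varphi(a,b)$ be $1$ if $s$ and $t$ lie in the same cycle of $\sigma$, and $0$ otherwise. A {\em rectangle} is a set of inputs of the form $A\times B$. A deterministic protocol with $c$ bits partitions the inputs into at most $2^c$ rectangles, on each of which its output is constant.

We identify $a$ with the $0$--$1$ matrix whose ones are at the positions $(x,a(x))$, and likewise for other bijections. If $\sigma$ has $\nu_r$ cycles of length $r$, then
\begin{equation}\label{hook}
\det(I-z\sigma)=\prod_{r\ge1}(1-z^r)^{\nu_r}=(1-z)\sum_{j=0}^{n-1}(-z)^j\chi^{(n-j,1^j)}(\sigma).
\end{equation}
This is the generating function of the hook characters used in \cite[Section 2]{BP}. If $a$ and $b$ are independent, with mean matrices $P$ and $Q$, then the mean of $\sigma$ is the doubly stochastic matrix $M=PQ$. We will substitute such a matrix into the left-hand side of \eqref{hook}, and use the expansion
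\begin{equation}\label{logdet}
-\log\det(I-zM)=\sum_{\ell\ge1}\frac{z^\ell}{\ell}\tr M^\ell,\qquad 0\le z<1.
\end{equation}
When one factor is uniform on all bijections, the determinant equals $1-z$.

Throughout, $n$ is sufficiently large, logarithms are natural, all implied constants are absolute, and $(m)_j=m(m-1)\cdots(m-j+1)$. We set
\[
K=\lceil n^{1/100}\rceil,\quad \gamma=K^{-10},\quad L=4K^{11},\quad \Delta=n^{1/4},\quad \delta=n^{-1/3}.
\]

A {\em cell} is a triple $\C=(A,B,Z)$, where $A\times B$ is a nonempty rectangle and $Z\subseteq Y$, such that for each $y\in Z$ the element $a^{-1}(y)$ is the same for all $a\in A$, and $b(y)$ is the same for all $b\in B$. Each $y\in Z$ thus gives a known step $a^{-1}(y)\to b(y)$ of $\sigma$, which we call a {\em link}. The links split $X$ into directed cycles and exactly $m=n-|Z|$ directed paths, single elements included. We call these paths {\em nodes}. Let $X'$ be the set of nodes, let $|x|$ be the number of elements in the node $x$, and put $Y'=Y\setminus Z$.

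An input in the cell defines bijections $a':X'\to Y'$ and $b':Y'\to X'$. Here $a'(x)$ is the image under $a$ of the last element of $x$, and $b'(y)$ is the node whose first element is $b(y)$. These bijections determine $a$ and $b$, so $|A|,|B|\le m!$. A cycle $(x_1,\dots,x_\ell)$ of $\sigma'=b'\circ a'$ corresponds to a cycle of $\sigma$ of length $\sum_i|x_i|$.

Probabilities {\em in a cell} refer to independent uniform $a\in A$ and $b\in B$. From now on $P$ and $Q$ are the $m\times m$ mean matrices of $a'$ and $b'$, and $M=PQ$. The cell is {\em large} if $m\ge0.98\,n$. It is {\em regular} if it is large and has the following two properties.
\begin{itemize}
\item[(R1)] All entries of $P$ and $Q$ are at most $K/m$.
\item[(R2)] If $A_1\subseteq A$ and $|A_1|\ge e^{-\Delta}|A|$, then the mean $P_1$ of $a'$ over $A_1$ satisfies $\sum_{x,y}|P_1(x,y)-P(x,y)|\le\delta m$. The same holds for $B$ and $Q$.
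\end{itemize}
In a regular cell, every nonempty product of the matrices $P$ and $Q$ has entries at most $K/m$. In particular, $\tr M^\ell\le K$ for $\ell\ge1$, and the sum of the squares of the entries of $M$ is at most $K$. Also, $M$ has operator norm $1$. A regular cell is {\em mixing} if
\[
\|(I-M)f\|\ge\gamma\|f\|\quad\text{for every real vector $f$ with coordinate sum $0$},
\]
where $\|\cdot\|$ is the Euclidean norm.

\section{Decomposition of a partition into regular cells}\label{decomp}
Let $\R$ be a partition of the inputs into rectangles, each labeled $0$ or $1$. Its {\em error} is the fraction of the inputs whose label differs from $\varphi$. A {\em decomposition} of $\R$ is a family of cells whose rectangles partition the inputs and refine $\R$. Each cell inherits a label. A uniformly random input selects a {\em random cell} of the decomposition.

A cell is {\em settled} if $s$ and $t$ belong to the same node, or if at least one of them lies on a cycle of links. In that case $\varphi$ is constant on the cell. The cell is {\em refuted} if it is settled and this constant differs from its label.

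For a doubly stochastic $n\times n$ matrix $U$, let $h(U)=-\sum U(x,y)\log U(x,y)$. For a nonempty set $A$ of bijections, let $H(A)$ be the maximum of $h$ on the convex hull of $A$. Then $0\le H(A)\le n\log n$, and $H$ cannot increase when we pass to a subset. Define the {\em cost} of a cell by
\begin{multline*}
g(\C)=\log\frac{(m!)^2}{|A||B|}+(n-m)\log\frac Ke+\frac{H(A)+H(B)}{\log n}\\
-4n\log K\cdot1_{\{\C\text{ is refuted}\}}.
\end{multline*}
A decomposition is {\em optimal} if it minimizes the expected cost of its random cell. There are finitely many decompositions, so an optimal one exists.

\begin{lemma}\label{large}
Suppose that $\R$ has at most $n^{n/10^5}$ rectangles and error at most $10^{-4}$. Then the random cell of an optimal decomposition is large with probability at least $0.9$.
\end{lemma}

\begin{proof}
Regard $\R$ itself as a decomposition, with $Z=\emptyset$ in every cell. The expectation of the first term of $g$ is then the entropy of the partition. So the expected cost is at most $10^{-5}n\log n+2n$.

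In any decomposition the first and third terms of $g$ are nonnegative. Refuted cells have total probability at most $10^{-4}$, since they consist of mislabeled inputs. Hence an optimal decomposition satisfies
\[
\ex[n-m]\log(K/e)\le10^{-5}n\log n+2n+4\cdot10^{-4}n\log K.
\]
Thus $\ex[n-m]\le(0.0014+o(1))n$, and Markov's inequality completes the proof.
\end{proof}

Optimality will be used through one inequality. Split a cell $\C$ of an optimal decomposition into cells $\C_i=(A_i,B_i,Z_i)$ with $Z_i\supseteq Z$. Put $p_i=|A_i||B_i|/(|A||B|)$ and $j_i=|Z_i\setminus Z|$. If $\C$ is refuted, then so is every $\C_i$, and we put $r=0$. Otherwise, let $r$ be the sum of the $p_i$ over the refuted $\C_i$. The inequality $\sum_ip_ig(\C_i)\ge g(\C)$ reads
\begin{multline}\label{split}
\sum_ip_i\left[\log\frac1{p_i\,(m)_{j_i}^2}+j_i\log\frac Ke\right]\\
\ge4rn\log K+\sum_ip_i\frac{H(A)-H(A_i)+H(B)-H(B_i)}{\log n}.
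\end{multline}
Every term on the right-hand side is nonnegative.

\begin{lemma}\label{regular}
Every large cell of an optimal decomposition is regular.
\end{lemma}

\begin{proof}
We will use the bound $-p\log p-(1-p)\log(1-p)\le p\log(e/p)$.

Let $p=P(x,y)>0$, and let $A_1$ be the set of $a\in A$ with $a'(x)=y$. Split $\C$ into $(A\setminus A_1,B,Z)$ and at most $m$ cells of the form $(A_1,B_i,Z\cup\{y\})$, one for each value of $b(y)$. Empty parts are omitted. The left-hand side of \eqref{split} is at most
\[
p\left[\log\frac ep+\log m-2\log m+\log\frac Ke\right]=p\log\frac K{pm}.
\]
So $p\le K/m$. For an entry of $Q$, we fix $b(y)$ and split $A$ according to $a^{-1}(y)$. This proves (R1).

Now let $A_1\subseteq A$ with $|A_1|\ge e^{-\Delta}|A|$. Let $U$ and $U_1$ be the $n\times n$ mean matrices of $A$ and $A_1$. The nonnegative function $-\sum_x\log U_1(x,a(x))$ has mean $h(U_1)$ on $A_1$. Let $A_2\subseteq A_1$ be the set where it is at most $h(U_1)+1$. By Markov's inequality,
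\[
p:=\frac{|A_2|}{|A|}\ge\frac{e^{-\Delta}}{n\log n+1}.
\]
Every $V$ in the convex hull of $A_2$ satisfies
\[
h(V)\le-\sum_{x,y}V(x,y)\log U_1(x,y)\le h(U_1)+1,
\]
by Gibbs' inequality applied to each row. So $H(A_2)\le h(U_1)+1$. Splitting $\C$ into $(A_2,B,Z)$ and $(A\setminus A_2,B,Z)$, we get from \eqref{split} that $H(A)-H(A_2)\le\log n\cdot\log(e/p)$. Therefore
\begin{equation}\label{nearmax}
H(A)-h(U_1)=O(\Delta\log n).
\end{equation}
Taking $A_1=A$ shows that \eqref{nearmax} holds for $U$ as well. By Pinsker's inequality in each row,
\[
H(A)\ge h\Bigl(\frac{U+U_1}2\Bigr)\ge\frac{h(U)+h(U_1)}2+\frac18\sum_x\Bigl(\sum_y|U(x,y)-U_1(x,y)|\Bigr)^2.
\]
Together with \eqref{nearmax} and the Cauchy--Schwarz inequality, this gives
\[
\sum_{x,y}|U(x,y)-U_1(x,y)|=O\bigl(\sqrt{n\Delta\log n}\,\bigr)\le\delta m.
\]
As $P$ and $P_1$ are corresponding submatrices of $U$ and $U_1$, property (R2) follows. The argument for $B$ is the same.
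\end{proof}

\section{Probability that $\sigma$ follows a short walk}\label{walks}
Fix a regular cell. A {\em walk} of length $\ell$ from $u$ to $v$ is a sequence $\omega=(x_0,y_1,x_1,\dots,y_\ell,x_\ell)$, with $x_i\in X'$, $y_i\in Y'$, $x_0=u$ and $x_\ell=v$. Its {\em arcs} are $\alpha_i=(x_{i-1},y_i)$ and $\beta_i=(y_i,x_i)$. It {\em occurs} if $a'(x_{i-1})=y_i$ and $b'(y_i)=x_i$ for all $i$. The {\em weight} of an arc is its entry in $P$ or $Q$, and the weight $w(\omega)$ of a walk is the product of the weights of its arcs. The walks of length $\ell$ from $u$ to $v$ have total weight $M^\ell(u,v)$.

Their total weight is thus at most $K/m$, so we need an estimate whose error is small compared with $1/m$.

\begin{lemma}\label{walk}
Let $u,v\in X'$, possibly equal, and let $1\le\ell\le L+1$. For every set $\Omega$ of walks of length $\ell$ from $u$ to $v$,
\[
\sum_{\omega\in\Omega}\pr(\omega\text{ occurs})\ge\sum_{\omega\in\Omega}w(\omega)-\frac{n^{-1/30}}m.
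\]
\end{lemma}

\begin{proof}
Put $\kappa=\sqrt\delta=n^{-1/6}$. Arrange the arcs of a walk in two lists,
\[
\alpha_1,\alpha_2,\dots,\alpha_\ell\qquad\text{and}\qquad\beta_\ell,\beta_1,\dots,\beta_{\ell-1}.
\]
The arcs at $u$ and $v$ come first because (R2) says nothing about one particular row or column. By independence, $\pr(\omega\text{ occurs})$ is the product of the conditional probabilities of the arcs, each given the earlier arcs of its own list.

Call an arc {\em deficient} if its weight is less than $m^{-3}$, or if this conditional probability is less than $1-\kappa$ times its weight. We inspect each list only up to its first deficient arc. A walk without deficient arcs occurs with probability at least $(1-2\ell\kappa)w(\omega)$. So the total loss from these walks is at most $2\ell\kappa K/m$. It remains to bound the total weight of the other walks.

The arcs $\alpha_1$ and $\beta_\ell$ can be deficient only by having weight less than $m^{-3}$. The walks in which this happens have total weight at most $2m^{-2}\cdot K/m$.

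Next, suppose that a nonempty initial part of one list has no deficient arc. Then it occurs with probability at least $(m^{-3}/2)^{L+1}\ge e^{-\Delta}$. By (R2), the arcs that would be deficient in the next position have total weight at most
\begin{equation}\label{defi}
m^2\cdot m^{-3}+\delta m/\kappa\le2\kappa m.
\end{equation}

Consider the walks in which $\alpha_i$, with $i\ge2$, is the first deficient arc of its list. Fix the walk up to $y_{i-1}$; the weights of all such initial segments sum to $1$. The arc $\beta_{i-1}$ has weight at most $K/m$, and \eqref{defi} applies to $\alpha_i$. The continuations from $y_i$ to $v$ have total weight $(QM^{\ell-i})(y_i,v)\le K/m$. So these walks have total weight at most $2\kappa K^2/m$.

Finally, consider the walks in which $\beta_i$, with $i<\ell$, is the first deficient arc of its list. Fix the walk up to $x_{i-1}$, and fix $\beta_\ell$. The weights of these choices sum to $1$, since the column $v$ of $Q$ sums to $1$. The arc $\alpha_i$ has weight at most $K/m$, and \eqref{defi} applies to $\beta_i$. The connections from $x_i$ to $y_\ell$ have total weight $(M^{\ell-i-1}P)(x_i,y_\ell)\le K/m$. Again we get at most $2\kappa K^2/m$.

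Altogether the loss is $O(\kappa LK^2/m)$, and $\kappa LK^2=O(n^{0.13-1/6})=o(n^{-1/30})$.
\end{proof}

\begin{corollary}\label{hit}
Let $u$ and $u'$ be distinct nodes of a mixing cell, and let $v\in\{u,u'\}$. With probability at least $L/(3n)$, the sequence $\sigma'(u),\dots,(\sigma')^{L+1}(u)$ meets $\{u,u'\}$, and does so first at $v$.
\end{corollary}

\begin{proof}
Let $M_0$ be obtained from $M$ by subtracting $1/m$ from every entry. The rows and columns of $M_0$ have sum $0$ and squared norm at most $K/m$. On the vectors with sum $0$, the operator
\[
T=I+M+\dots+M^{L-1}=(I-M^L)(I-M)^{-1}
\]
has norm at most $2/\gamma$. Hence
\[
\sum_{\ell=2}^{L+1}M^\ell(u,v)=\frac Lm+(M_0TM_0)(u,v)\ge\frac Lm-\frac{2K}{\gamma m}=\frac L{2m}.
\]
For each $\ell$, the walks from $u$ to $v$ with some $x_i\in\{u,u'\}$, $0<i<\ell$, have total weight at most $2L(K/m)^2$. The remaining walks, of all lengths, define disjoint events. By Lemma \ref{walk}, one of them occurs with probability at least
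\[
\frac L{2m}-L\left(\frac{2LK^2}{m^2}+\frac{n^{-1/30}}m\right)\ge\frac L{3n}.\qedhere
\]
\end{proof}

\section{The generating function of the hook characters in a cell}\label{hooks}
For a regular cell, define
\[
\Lambda(\C)=-\log\det\bigl(I-(1-\gamma)M\bigr).
\]
If a factor is uniform on all bijections, then $\Lambda=\log(1/\gamma)=10\log K$. We bound $\Lambda$ from above by a count of cycles, and from below in terms of mixing. Let $\nu$ be the number of cycles of $\sigma$ of length at most $KL$.

\begin{lemma}\label{upper}
In every regular cell, $\Lambda(\C)\le\ex[\nu\mid\C]+O(1)$.
\end{lemma}

\begin{proof}
Fix $\ell\le L$ and consider the walks of length $\ell$ with $x_0=x_\ell$. Their total weight is $\tr M^\ell$. Call such a walk {\em proper} if $x_1,\dots,x_\ell$ are distinct and $\sum_{i=1}^\ell|x_i|\le KL$.

The walks with a repeated node have total weight at most $\ell^2m(K/m)^2$. Moreover,
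\[
\sum_\omega w(\omega)\sum_{i=1}^\ell|x_i|=\ell\sum_{x\in X'}|x|\,M^\ell(x,x)\le\frac{\ell Kn}m\le2\ell K,
\]
so the walks with $\sum_i|x_i|>KL$ have total weight at most $2\ell/L$. Apply Lemma \ref{walk} at each of the $m$ starting nodes. The expected number of proper walks of length $\ell$ that occur is then at least
\[
\tr M^\ell-\frac{2\ell}L-\frac{L^2K^2}m-n^{-1/30}.
\]
A proper walk that occurs traces a cycle of $\sigma$ counted by $\nu$, and this cycle arises from exactly $\ell$ proper walks, all of length $\ell$. Dividing by $\ell$ and summing, we obtain
\[
\ex[\nu\mid\C]\ge\sum_{\ell\le L}\frac{\tr M^\ell}\ell-2-o(1).
\]
In \eqref{logdet} with $z=1-\gamma$, the terms with $\ell>L$ add up to at most $K/(\gamma L)=1/4$. The claim follows.
\end{proof}

The matrix $M$ need not be normal, so a vector that $M$ nearly fixes need not come from an eigenvalue equally close to $1$. Mehta and Schulman \cite{MS} studied this phenomenon, and obtained bounds that depend on the dimension. We need a bound that depends on $K$ instead.

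\begin{lemma}\label{lower}
In every regular cell, $\Lambda(\C)\ge8.1\log K-O(1)$. If the cell is not mixing, then $\Lambda(\C)\ge16.2\log K-O(1)$.
\end{lemma}

\begin{proof}
For matrices, write $\langle U,V\rangle=\tr(U^TV)$ and $\|U\|_2^2=\langle U,U\rangle$. For $0<z<1$, put
\[
R=zM,\quad G=(I-R)^{-1},\quad F=GR=\sum_{\ell\ge1}R^\ell,\quad S=\langle R,F\rangle.
\]
Then $\|R\|_2^2\le K$, and $RF=FR=F-R$. Since $R^T$ is a contraction,
\[
\|(I-R^T)F\|_2^2\le2\|F\|_2^2-2\langle RF,F\rangle=2\langle(I-R)F,F\rangle=2S.
\]
Also $\tr(RR^TF)=\tr(R^TFR)=S-\|R\|_2^2$. As $\tr R\ge0$, we conclude that
\begin{equation}\label{trace}
\begin{aligned}
\tr F\ge\tr(RF)&=\tr(RR^TF)+\tr\bigl(R(I-R^T)F\bigr)\\
&\ge S-K-\sqrt{2KS}\ge0.9\,S-6K.
\end{aligned}
\end{equation}

To bound $S$, note that for every orthonormal basis $f_1,\dots,f_m$,
\[
S=\tr(R^TGR)=\sum_i\langle Rf_i,GRf_i\rangle.
\]
Each term is nonnegative, because it equals $\langle(I-R)v,v\rangle$ with $v=GRf_i$. If a unit vector $f$ satisfies $\|(I-M)f\|\le\gamma$, then $\|M^jf-f\|\le j\gamma$ for all $j$. Hence $\langle Mf,M^{j-1}f\rangle\ge1-j\gamma$, and
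\[
\langle Rf,GRf\rangle=\sum_{j\ge2}z^j\langle Mf,M^{j-1}f\rangle\ge\frac1{1-z}-2-\frac\gamma{(1-z)^2}.
\]
The constant unit vector is such an $f$. If the cell is not mixing, there is a second one orthogonal to it. Let $k=1$ for a mixing cell, and $k=2$ otherwise. By \eqref{trace},
\[
\tr F\ge0.9\,k\left(\frac1{1-z}-2-\frac\gamma{(1-z)^2}\right)-6K.
\]
By \eqref{logdet}, the derivative of $-\log\det(I-zM)$ is $z^{-1}\tr F\ge\tr F\ge0$. Integrating over $1-1/K\le z\le1-\gamma$ gives
\[
\Lambda(\C)\ge0.9\,k\log\frac1{K\gamma}-O(1)=8.1\,k\log K-O(1).\qedhere
\]
\end{proof}

\begin{corollary}\label{mixing}
Under the hypotheses of Lemma \ref{large}, the random cell of an optimal decomposition is mixing with probability at least $0.3$.
\end{corollary}

\begin{proof}
Let $p$ be the probability that the cell is large, and $q$ the probability that it is mixing. Large cells are regular by Lemma \ref{regular}. For a uniformly random input, $\sigma$ is a uniformly random permutation, so
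\[
\ex[\nu]=\sum_{j\le KL}\frac1j=12\log K+O(1).
\]
The cells are disjoint and $\nu\ge0$. Hence Lemmas \ref{upper} and \ref{lower} give
\[
8.1\,(2p-q)\log K\le12\log K+O(1).
\]
Since $p\ge0.9$, we get $q\ge1.8-12/8.1-o(1)>0.3$.
\end{proof}

{\bf Note.\/} Prescribe a set $X_1\subset X$ of size about $n/2$ that contains $s$ but not $t$, prescribe $Y_1=a(X_1)$, and require $b(Y_1)=X_1$. This defines a rectangle of density $2^{-O(n)}$ on which $\varphi=0$. In it, $\det(I-zM)=(1-z)^2$, and $\sigma$ has twice the usual number of short cycles. The proof above shows why rectangles of this kind cannot make up a large part of a partition.

\section{Probability that a protocol errs}\label{error}
We can now prove our main result.

\begin{theorem}\label{main}
For all sufficiently large $n$, every labeled partition of the inputs into at most $n^{n/10^5}$ rectangles has error greater than $10^{-4}$. Consequently, every public-coin protocol that computes $\varphi$ with error probability at most $1/3$ uses $\Omega(n\log n)$ bits.
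\end{theorem}

\begin{proof}
Suppose that $\R$ is a counterexample to the first statement, and take an optimal decomposition of $\R$.

A large cell has at most $n/50$ links. If it is settled, then each of its inputs satisfies $\sigma^j(x)=x'$ for some $x,x'\in\{s,t\}$ and some $1\le j\le n/50$. For a uniformly random permutation, the orbit of $x$ first reaches $x'$ at a given positive time with probability at most $1/n$. So the cells that are large and settled have total probability at most $4/50$. By Corollary \ref{mixing}, some cell $\C$ is mixing and not settled.

Let $u$ and $u'$ be the nodes of $\C$ that contain $s$ and $t$. They are distinct. Follow $a'$ and $b'$ alternately from $u$, and stop on reaching $\{u,u'\}$ or after $L+1$ applications of $\sigma'$, whichever comes first. Split $\C$ according to the resulting walk, and in each part add to $Z$ the elements of $Y'$ on that walk. The parts are cells $\C_i$, and $j_i\le L+1$ is the length of the $i$-th walk.

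If $a'$ and $b'$ were uniform on all bijections, the $i$-th walk would occur with probability $(m)_{j_i}^{-2}$. These events are disjoint, so $\sum_i(m)_{j_i}^{-2}\le1$. By Gibbs' inequality, the left-hand side of \eqref{split} is therefore at most $(L+1)\log K$.

A walk that ends at $u'$ gives a settled cell with $\varphi=1$. A walk that ends at $u$ closes a cycle of links through $s$ that avoids $t$, so it gives a settled cell with $\varphi=0$. One of these two outcomes contradicts the label of $\C$. By Corollary \ref{hit}, it has probability $r\ge L/(3n)$. So the right-hand side of \eqref{split} is at least $\frac43L\log K>(L+1)\log K$, a contradiction.

For the second statement, repeat the protocol a constant number of times and take the majority, so that the error probability is at most $10^{-4}$. Some choice of the coins then gives a deterministic protocol with error at most $10^{-4}$ on a uniformly random input, and the first statement applies.
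\end{proof}

\section{Connectivity, matchings and related problems}\label{conseq}
All protocols and algorithms in this section are randomized, with error probability at most $1/3$. Instances are padded to the required size in the obvious way.

\begin{theorem}\label{st}
The communication complexity of $s$--$t$ connectivity on $N$ vertices is $\Theta(N\log N)$. The lower bound holds even for graphs of maximum degree $2$.
\end{theorem}

\begin{proof}
Alice takes the edges $\{x,a(x)\}$. For each $y\in Y$, Bob takes a path from $y$ to $b(y)$ through one new vertex. The union is a simple $2$-regular graph on $3n$ vertices, in which $s$ and $t$ are connected if and only if $\varphi(a,b)=1$. Now apply Theorem \ref{main}. For the upper bound, Alice sends a spanning forest of her graph.
\end{proof}

\begin{theorem}\label{bpm}
Deciding whether a bipartite graph on $N$ vertices has a perfect matching requires $\Omega(N\log N)$ bits of communication, even for graphs of maximum degree $2$.
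\end{theorem}

\begin{proof}
We use the standard reduction from reachability. View $a$ and $b$ as the arcs of a directed graph on $X\cup Y$. Take a left vertex $v^+$ for each $v\ne t$, and a right vertex $v^-$ for each $v\ne s$. Give Alice the edges $v^+v^-$ for $v\ne s,t$. For each arc $(u,v)$ with $u\ne t$ and $v\ne s$, give its owner the edge $u^+v^-$.

A directed path from $s$ to $t$, together with the edges $v^+v^-$ for the vertices off the path, yields a perfect matching. Conversely, following a perfect matching from $s^+$ traces a directed path, which can end only at $t$. So a perfect matching exists if and only if $\varphi(a,b)=1$.
\end{proof}

Harvey \cite{Harvey} used communication complexity and representations of the symmetric group to prove a linear query lower bound for matroid intersection. Blikstad et al.\ \cite{BMNT} improved it to $\Omega(N\log N)$ for deterministic algorithms. Theorem \ref{main} gives the same order for randomized ones.

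\begin{corollary}
Computing the maximum size of a common independent set of two matroids on $N$ elements requires $\Omega(N\log N)$ independence queries, even for partition matroids.
\end{corollary}

\begin{proof}
Add a new element $x^*$ to $X$ and a new element $y^*$ to $Y$. Alice forms the pairs $\{t,y^*\}$, $\{x^*,a(t)\}$, and $\{x,a(x)\}$ for the other $x$. Bob forms the pairs $\{y^*,x^*\}$ and $\{y,b(y)\}$ for the other $y$. A set is independent for a player if it avoids $s$ and $y^*$ and contains at most one element of each of that player's pairs.

The pairs form even cycles that alternate between $X$ and $Y$. A common independent set of size $n+1$ must take from each cycle either exactly its elements in $X$ or exactly its elements in $Y$. So one exists if and only if $s$ and $y^*$ lie on different cycles, that is, $\varphi(a,b)=0$. The players can simulate each query with one bit.
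\end{proof}

In {\em pointer chasing}, each player holds a function from $[N]$ to itself. The goal is to find the point reached from a given start by $k$ alternate applications of the two functions.

\begin{corollary}
For $4\le k\le N$, pointer chasing requires $\Omega(k\log k)$ bits, with no restriction on the number of rounds.
\end{corollary}

\begin{proof}
Put $n=\lfloor k/2\rfloor$, identify $X$ and $Y$ with $[n]$, and let both functions fix all larger points. Alice uses $a$. Bob uses $b$, except that he sends $b^{-1}(s)$ to $n+1$ and $b^{-1}(t)$ to $n+2$. Starting from $s$, the pointer ends at $n+2$ if and only if $\varphi(a,b)=1$.
\end{proof}

Fischer et al.\ \cite{FORR} proved the lower bound $\Omega(k\log(N/k))$ for this problem. The two bounds together show that the trivial protocol, with $O(k\log N)$ bits, is optimal.

\medskip
{\bf Note.\/} The usual simulations carry Theorems \ref{st} and \ref{bpm} over to other models. A $p$-pass streaming algorithm for either problem needs $\Omega(p^{-1}N\log N)$ bits of memory. Also, the players can answer a cut query with $O(\log N)$ bits, so $s$--$t$ connectivity needs $\Omega(N)$ cut queries. This matches the $O(N)$ queries with which Apers et al.\ \cite{Apers} find a spanning forest.

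\begin{thebibliography}{99}
\bibitem{Apers} S. Apers, Y. Efron, P. Gawrychowski, T. Lee, S. Mukhopadhyay and D. Nanongkai, Cut query algorithms with star contraction, FOCS 2022; arXiv:2201.05674.
\bibitem{Austin} T. Austin, Multi-variate correlation and mixtures of product measures, {\em Kybernetika} 56 (2020).
\bibitem{BFS} L. Babai, P. Frankl and J. Simon, Complexity classes in communication complexity theory, FOCS 1986.
\bibitem{Bernardi} O. Bernardi, R. R. X. Du, A. H. Morales and R. P. Stanley, Separation probabilities for products of permutations, {\em Combin. Probab. Comput.} 23 (2014).
\bibitem{BBEMN} J. Blikstad, J. van den Brand, Y. Efron, S. Mukhopadhyay and D. Nanongkai, Nearly optimal communication and query complexity of bipartite matching, FOCS 2022; arXiv:2208.02526.
\bibitem{BMNT} J. Blikstad, S. Mukhopadhyay, D. Nanongkai and T.-W. Tu, Fast algorithms via dynamic-oracle matroids, STOC 2023.
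\bibitem{BP} M. B\'ona and B. Pittel, On the cycle structure of the product of random maximal cycles, arXiv:1601.00319.
\bibitem{FORR} O. Fischer, R. Oshman, A. Ros\'en and T. Roth, Pointer chasing with unlimited interaction, arXiv:2508.19158.
\bibitem{GPW} M. G\"o\"os, T. Pitassi and T. Watson, Query-to-communication lifting for BPP, FOCS 2017.
\bibitem{HMT} A. Hajnal, W. Maass and G. Tur\'an, On the communication complexity of graph properties, STOC 1988.
\bibitem{Harvey} N. J. A. Harvey, Matroid intersection, pointer chasing, and Young's seminormal representation of $S_n$, SODA 2008.
\bibitem{MS} J. C. Mehta and L. J. Schulman, Edge expansion and spectral gap of nonnegative matrices, SODA 2020.
\bibitem{Pittel} B. Pittel, Another proof of the Harer--Zagier formula, {\em Electron. J. Combin.} 23 (2016).
\bibitem{RRV} J. Radhakrishnan, C. Reddy and R. Venkat, Optimal two-round communication lower bound for graph connectivity via pointer chasing, ITCS 2026.
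\bibitem{RM} R. Raz and P. McKenzie, Separation of the monotone NC hierarchy, {\em Combinatorica} 19 (1999).
\bibitem{RS} R. Raz and B. Spieker, On the ``log rank''-conjecture in communication complexity, {\em Combinatorica} 15 (1995).
\bibitem{Stanley} R. P. Stanley, Two enumerative results on cycles of permutations, {\em European J. Combin.} 32 (2011).
\bibitem{SW} X. Sun and D. P. Woodruff, Tight bounds for graph problems in insertion streams, APPROX/RANDOM 2015.
\bibitem{Zhang} Z. Zhang, Settling nondeterministic communication complexity of graph connectivity, arXiv:2610.32346.
\end{thebibliography}

\end{document}
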